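\documentclass{amsproc}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Ph}{\mathcal{P}^h}
\newcommand{\et}{\vec e_\vartheta}
\newcommand{\step}[1]{\par\medskip\centerline{\bf #1}\nopagebreak\smallskip}

\begin{document}
\title[An integral test for Navier--Stokes singular sets]{An integral test for the singular set of weak limits of Navier--Stokes solutions.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
With no hypothesis on the pressures, we show that the singular set of a weak limit of dissipative Navier--Stokes solutions has zero parabolic Hausdorff measure for every gauge $h$ such that $\int_0 dr/\sqrt{r\,h(r)}=+\infty$, for instance $h(r)=r\log^2(1/r)$. For the Navier--Stokes inequality, this condition is both necessary and sufficient.
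\end{abstract}

\maketitle

\section{Local weak solutions and gauges.}

We study the size of the singular set in the framework of Chamorro, Lemari\'e-Rieusset and Mayoufi \cite{CLM2}, where nothing is required of the pressure. Throughout, $\Omega$ is a domain of $\R\times\R^3$. For $z=(t,x)$ we write $Q_r(z)=(t-r^2,t+r^2)\times B(x,r)$.

\begin{definition}[\bf Dissipative solutions]
Let $\vec f\in L^2_{\rm loc}(\Omega)$ be divergence-free.
\begin{itemize}
\item[A)] A \emph{local weak solution} with force $\vec f$ is a divergence-free field $\vec u$, locally in $L^\infty_tL^2_x\cap L^2_tH^1_x$, such that $\partial_t\vec u-\Delta\vec u+\vec u\cdot\vec\nabla\vec u-\vec f$ vanishes on divergence-free test fields.
\item[B)] It is \emph{dissipative} if, for a spatial mollifier $\varphi_\epsilon$,
$$M(\vec u)=\lim_{\epsilon\to0}\;2(\varphi_\epsilon*\vec u)\cdot\varphi_\epsilon*(\vec u\cdot\vec\nabla\vec u)-\Div(|\vec u|^2\vec u)\ \ge0 .$$
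\item[C)] The \emph{singular set} $\Sigma(\vec u)$ consists of the points near which $\vec u$ is not essentially bounded.
\end{itemize}
\end{definition}

The defect $M(\vec u)$ goes back to Duchon and Robert \cite{DUC}. It always exists in $\mathcal D'$ and it vanishes if $\vec u$ is locally bounded \cite[Section 3]{CLM2}.

\begin{definition}[\bf Gauges]
A \emph{gauge} is a non-decreasing function $h:(0,1]\to(0,+\infty)$ such that $h(0^+)=0$ and $h(r)/r$ is non-increasing. The associated parabolic Hausdorff measure is
$$\Ph(X)=\lim_{\delta\to0}\ \inf\Big\{\sum_i h(r_i):\ X\subset\bigcup_iQ_{r_i}(z_i),\ r_i\le\delta\Big\}.$$
\end{definition}

Our main result is the following.

\begin{theorem}[\bf Integral test for a weak limit]\label{MAIN}
Let $\vec u_n$ be local weak solutions on $\Omega$ with forces $\vec f_n$. Suppose that, on every cylinder $Q\subset\subset\Omega$,
\begin{itemize}
\item $\vec f_n$ tends weakly to $\vec f$ in $L^2_tH^1_x(Q)$,
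\item $(\vec u_n)$ is bounded in $L^\infty_tL^2_x(Q)$ and tends weakly to $\vec u$ in $L^2_tH^1_x(Q)$,
\item each $\vec u_n$ is bounded or, more generally, dissipative.
\end{itemize}
Then $\vec u$ is a dissipative solution with force $\vec f$, and $\Ph(\Sigma(\vec u))=0$ for every gauge $h$ such that
\begin{equation}\label{TEST}
\int_0^1\frac{dr}{\sqrt{r\,h(r)}}=+\infty .
\end{equation}
\end{theorem}

The case $h(r)=r$ is the main theorem of \cite{CLM2}. Condition (\ref{TEST}) holds if, near $0$,
$$h(r)=r\log^2(1/r)\qquad\text{or}\qquad h(r)=r\log^2(1/r)\,\big(\log\log(1/r)\big)^2 .$$
To our knowledge this is new even for one suitable solution without force. In that case the best earlier result, due to Lei and Ren \cite{LR}, has the first power of the logarithm (see Section \ref{PART}).

The proof uses the equations only through the following consequences.

\begin{definition}[\bf Navier--Stokes inequality]
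Let $\vec f\in L^{5/3}_{\rm loc}(\Omega)$. A pair $(\vec u,p)$ solves the \emph{Navier--Stokes inequality} with force $\vec f$ if $\vec u$ is divergence-free and locally in $L^\infty_tL^2_x\cap L^2_tH^1_x$, if $p\in L^{3/2}_{\rm loc}(\Omega)$, and if, in $\mathcal D'(\Omega)$,
\begin{gather}
-\Delta p=\sum_{i,j}\partial_i\partial_j(u_iu_j),\label{POIS}\\
\partial_t|\vec u|^2\le\Delta|\vec u|^2-2|\vec\nabla\otimes\vec u|^2-\Div\big((|\vec u|^2+2p)\vec u\big)+2\vec u\cdot\vec f.\label{LEI}
\end{gather}
\end{definition}

For any $\vec u$ locally in $L^2_tH^1_x$, define the \emph{concentration set}
$$\Sigma^*(\vec u)=\Big\{z\in\Omega:\ \limsup_{r\to0}\frac1r\iint_{Q_r(z)}|\vec\nabla\otimes\vec u|^2>0\Big\}.$$

\begin{theorem}[\bf The test is exact for the inequality]\label{EXACT}
Let $h$ be a gauge.
\begin{itemize}
\item[A)] If (\ref{TEST}) holds, then $\Ph(\Sigma^*(\vec u))=0$ for every solution $(\vec u,p)$ of the Navier--Stokes inequality.
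\item[B)] If (\ref{TEST}) fails, there is a solution of the Navier--Stokes inequality on $(0,+\infty)\times\R^3$, with $\vec f=0$ and $\vec u\in L^\infty_tL^2_x\cap L^2_t\dot H^1_x$, which is smooth before some time $T$ and satisfies $\Ph(\Sigma(\vec u)\cap\Sigma^*(\vec u))>0$.
\end{itemize}
\end{theorem}

Thus $2$ is the largest power of the logarithm that can be deduced from (\ref{POIS}) and (\ref{LEI}). The fields of part B) are not claimed to solve the \emph{equations} with an admissible force. We do not decide whether true solutions obey a better bound, such as a dimension smaller than one.

\section{Pressure.}

The pressure of a dissipative solution may be a mere distribution. This difficulty is removed by the harmonic corrections of Wolf \cite{WOL} and of \cite{CLM1}. We quote the result from \cite[Lemma 3.2 and Theorem 3.3]{CLM2}.

\begin{theorem}[\bf Harmonic correction]\label{HARM}
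Let $\vec u$ be dissipative and let $Q\subset\subset\Omega$ be the product of an interval and a ball. There exist divergence-free fields $\vec H$ and $\vec F$ and a function $P$ such that
\begin{itemize}
\item $\vec H$ and $\vec\nabla\otimes\vec H$ are bounded on $Q$, $\vec F\in L^2(Q)$ and $P\in L^{3/2}(Q)$,
\item $\vec U=\vec u+\vec H$ satisfies $\partial_t\vec U=\Delta\vec U-\vec U\cdot\vec\nabla\vec U-\vec\nabla P+\vec F$ on $Q$,
\item $(\vec U,P,\vec F)$ satisfies (\ref{LEI}) on $Q$.
\end{itemize}
\end{theorem}

Taking the divergence of the equation gives (\ref{POIS}), so $(\vec U,P)$ solves the Navier--Stokes inequality on $Q$.

Until the end of Section \ref{PART}, $(\vec u,p)$ is a solution of the inequality with force $\vec f$. For $Q_r=Q_r(z)=I_r\times B_r\subset\subset\Omega$ we use the scale-invariant quantities
\begin{align*}
A(r)&=\frac1r\operatorname*{ess\,sup}_{t\in I_r}\int_{B_r}|\vec u|^2dx,&
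E(r)&=\frac1r\iint_{Q_r}|\vec\nabla\otimes\vec u|^2,\\
D(r)&=\frac1{r^2}\iint_{Q_r}\big(|\vec u|^3+|p|^{3/2}\big),&
\widetilde E(r)&=\frac1{r^{3/2}}\int_{I_r}\|\vec\nabla\otimes\vec u\|^2_{L^{12/7}(B_r)}\,dt,
\end{align*}
and $\Phi(r)=\|\vec f\|_{L^{5/3}(Q_r)}$. We write $E(z,r)$, and so on, when the center matters. Note that $\Phi(r)\to0$ as $r\to0$, and that $\widetilde E(r/4)\le CE(r)$ by H\"older's inequality.

\begin{lemma}[\bf Decay of the cubic terms]\label{CUB}
For $0<\theta\le1/8$,
$$D(\theta r)\le C\theta D(r)+C\theta^{-2}A(r)^{1/2}\widetilde E(r/4).$$
\end{lemma}

\begin{proof}
By scaling, take $r=1$. Let $B=B_{1/4}$, and let $\vec w$ be $\vec u$ minus its mean over $B$. Since $\Div\vec u=0$, we may replace $\vec u$ by $\vec w$ in (\ref{POIS}). Hence, for almost every $t$, $p$ is on $B$ the sum of $(-\Delta)^{-1}\sum\partial_i\partial_j(1_Bw_iw_j)$ and of a harmonic function. The Calder\'on--Zygmund inequality and the mean value property give
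$$\int_{B_\theta}\big(|\vec u|^3+|p|^{3/2}\big)\le C\theta^3\int_B\big(|\vec u|^3+|p|^{3/2}\big)+C\int_B|\vec w|^3.$$
By the inequalities of H\"older and Sobolev--Poincar\'e,
$$\int_B|\vec w|^3\le\|\vec w\|_{L^2(B)}\|\vec w\|_{L^4(B)}^2\le C\|\vec u\|_{L^2(B)}\|\vec\nabla\otimes\vec u\|_{L^{12/7}(B)}^2 .$$
We integrate over $I_\theta$ and divide by $\theta^2$.
\end{proof}

\section{Energy balance across scales.}

Estimates such as Lemma \ref{CUB} and the next lemma are classical \cite{CKN,LIN,LS,KUK}. What matters here is that they combine into a \emph{linear} recursion, valid for large as well as for small solutions.

\begin{lemma}[\bf Decay of the energy]\label{ENE}
For $0<\theta\le1/8$,
$$A(\theta r)+E(\theta r)\le C\theta^2A(r)+C\theta^{-2}D(r)+C\theta^{-1}\Phi(r)\big(A(r)+E(r)\big)^{1/2}.$$
\end{lemma}

\begin{proof}
Take $r=1$ and $z=0$. Let $\chi\in\mathcal D(Q_1)$ satisfy $0\le\chi\le1$ and $\chi=1$ on $Q_{1/2}$. For $t<\theta^2$, put
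$$\varphi=\theta^2\chi\,(2\theta^2-t)^{-3/2}\exp\Big(-\frac{|x|^2}{4(2\theta^2-t)}\Big).$$
Then $\varphi\ge c\theta^{-1}$ on $Q_\theta$, while $\varphi\le\theta^{-1}$, $|\vec\nabla\varphi|\le C\theta^{-2}$ and $|\partial_t\varphi+\Delta\varphi|\le C\theta^2$. Testing (\ref{LEI}), we get for almost every $s<\theta^2$
$$\int|\vec u(s)|^2\varphi(s)+2\iint_{t<s}|\vec\nabla\otimes\vec u|^2\varphi\le C\theta^2A(1)+C\theta^{-2}D(1)+2\theta^{-1}\Phi(1)\|\vec u\|_{L^{5/2}(Q_1)}.$$
Finally, $\|\vec u\|_{L^{5/2}(Q_1)}\le C\|\vec u\|_{L^{10/3}(Q_1)}\le C(A(1)+E(1))^{1/2}$.
\end{proof}

Set $Y(r)=\big(A(r)+E(r)+\theta^{-3}D(r)\big)^{1/2}$. The two lemmas give
$$Y(\theta r)^2\le C\theta\,Y(r)^2+C\theta^{-5}\,Y(r)\big(\widetilde E(r/4)+\Phi(r)\big).$$
We now fix $\theta\le1/8$, a power of $1/2$ with $C\theta\le1/4$. Completing the square, we obtain an absolute constant $C_0$ such that
\begin{equation}\label{REC}
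Y(\theta r)\le\tfrac12Y(r)+C_0\widetilde E(r/4)+C_0\Phi(r).
\end{equation}

\begin{proposition}[\bf Cost of a concentration point]\label{COST}\
\begin{itemize}
\item[A)] $\Sigma^*(\vec u)$ is relatively closed in $\Omega$.
\item[B)] Let $z\in\Sigma^*(\vec u)$. For every large enough $k_0$ there is $C_z<+\infty$ such that
$$\sum_{k=k_0}^{n-1}\frac{\widetilde E(z,\theta^k/4)}{E(z,\theta^k)^{1/2}}\ge\frac{n-k_0}{4C_0}-C_z\qquad\text{for all }n>k_0.$$
\end{itemize}
\end{proposition}

\begin{proof}
Since $\widetilde E(r/4)\le CY(r)^2$, there is an absolute $\epsilon_0>0$ such that $Y(r)\le\epsilon_0$ implies $Y(\theta r)\le\frac34Y(r)+C_0\Phi(r)$. Suppose that, for some $r$,
\begin{equation}\label{SMALL}
Y(z,r)\le\epsilon_0\quad\text{and}\quad C_0\Phi(z,r)\le\epsilon_0/4 .
\end{equation}
By induction, (\ref{SMALL}) holds at every scale $\theta^jr$. As $\Phi\to0$, it follows that $Y(z,\theta^jr)\to0$, and so $z\notin\Sigma^*(\vec u)$.

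A) If $z\notin\Sigma^*(\vec u)$, then $\widetilde E(z,r)\to0$, and (\ref{REC}) gives $Y(z,\theta^k)\to0$. For $z'\in Q_{r/2}(z)$ we have $Y(z',r/2)\le2Y(z,r)$ and $\Phi(z',r/2)\le\Phi(z,r)$. With $r=\theta^k$ small, (\ref{SMALL}) therefore holds at scale $r/2$ at all these points $z'$.

B) Take $k_0$ so large that $C_0\Phi(z,\theta^{k_0})\le\epsilon_0/4$. For $k\ge k_0$, (\ref{SMALL}) must fail, so that $Y_k=Y(z,\theta^k)>\epsilon_0$. By (\ref{REC}), $Y_{k+1}\le\frac34Y_k+C_0\widetilde E(z,\theta^k/4)$. Using $\log s\le s-1$ and $Y_k\ge E(z,\theta^k)^{1/2}>0$, we find
$$\log\frac{Y_{k+1}}{Y_k}\le-\frac14+C_0\frac{\widetilde E(z,\theta^k/4)}{E(z,\theta^k)^{1/2}}.$$
We sum over $k$ and use $Y_n>\epsilon_0$.
\end{proof}

\section{Dissipation and partial regularity.}\label{PART}

A solution of the equations is called suitable if its pressure is locally in $L^{3/2}$ and (\ref{LEI}) holds. For such solutions, Caffarelli, Kohn and Nirenberg \cite{CKN} obtained the gauge $h(r)=r$ (see also \cite{LIN,LS}). Choe and Lewis \cite{CL} gained a factor $\log^\alpha(1/r)$ with $\alpha<3/44$. The range of $\alpha$ was enlarged in \cite{RWW}, and a logarithmic gain without pressure is given in \cite{WWZ}. The strongest result that we know of is this one \cite{LR}.

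\begin{theorem}[\bf Lei and Ren's theorem]
If $\vec u$ is a suitable solution without force, then $\Ph(\Sigma(\vec u))=0$ for $h(r)=r\log(1/r)$.
\end{theorem}

Lei and Ren remark that a further factor $\log\log\log(1/r)$ and a force in $L^q$, $q>5/2$, can be allowed. Two ideas below come from these works: measuring the gradient with an exponent smaller than $2$ (it is $9/5$ in \cite{CL,LR}), and summing the dissipation over the scales \cite{LR}. The second logarithm comes from the square root in Proposition \ref{COST}, which Proposition \ref{SUM} exploits without loss.

A \emph{dyadic cube} of size $\ell_R=2^{-j}\le1$ is a product $R=I\times J$ of a half-open dyadic interval of length $\ell_R^2$ and a half-open dyadic cube of $\R^3$ of side $\ell_R$. Let $I^*$ and $J^*$ be their concentric triples, and $R^*=I^*\times J^*$. If $R'\subset R$ then $R'^*\subset R^*$, and
\begin{equation}\label{INCL}
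Q_{\ell_R}(z)\subset R^*\subset Q_{4\ell_R}(z)\qquad\text{for }z\in R.
\end{equation}
We recall Frostman's lemma: a compact set with positive measure $\Ph$ carries a non-zero finite measure $\nu$ such that
\begin{equation}\label{FROST}
\nu(Q_r(z))\le h(r)\qquad\text{for all }z\text{ and all }r\le1 .
\end{equation}
The usual proof on the dyadic tree \cite[Section 3.1]{BP} applies unchanged to the cubes above.

In the next two statements, $\nu$ is a compactly supported measure satisfying (\ref{FROST}), and $g\ge0$ is any function in $L^2(\R\times\R^3)$. We put
$$\beta_R=\Big(\frac{\nu(R)}{h(\ell_R)}\Big)^{1/2}\ell_R^{-1/2}\int_{I^*}\|g(t,\cdot)\|^2_{L^{12/7}(J^*)}\,dt,\qquad m_R=\sum_{R'\subset R}\beta_{R'} .$$

\begin{lemma}[\bf Packing]\label{PACK}
For every dyadic cube $R$, we have $m_R\le C\iint_{R^*}g^2$.
\end{lemma}

\begin{proof}
We use Carleson's embedding argument at each fixed time $t\in I^*$. For a dyadic $J'\subset J$ of side $\ell$, set
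$$c_{J'}=\ell^3\sum_{I'}\Big(\frac{\nu(I'\times J')}{h(\ell)}\Big)^{1/2},$$
where $I'$ runs over the three dyadic intervals of length $\ell^2$ with $t\in I'^*$.

Let $J''\subset J$ be dyadic of side $L\ge\ell$. There are $3(L/\ell)^3$ cubes $I'\times J'$ of size $\ell$ with $J'\subset J''$ and $t\in I'^*$. They are disjoint and lie in $[t-2L^2,t+2L^2]\times J''$, whose mass is at most $Ch(L)$. By the Cauchy--Schwarz inequality and $h(L)/h(\ell)\le L/\ell$, the corresponding $c_{J'}$ add up to at most
$$C\ell^3(L/\ell)^{3/2}\big(h(L)/h(\ell)\big)^{1/2}\le CL^2\ell .$$
Summing over $\ell$ gives
\begin{equation}\label{CARL}
\sum_{J'\subset J''}c_{J'}\le C|J''|.
\end{equation}

Let $\mathcal M$ be the Hardy--Littlewood maximal operator on $\R^3$, and let $\Psi=\big(\mathcal M(1_{J^*}\,g(t,\cdot)^{12/7})\big)^{7/6}$. Then
$$\ell^{-1/2}\|g(t,\cdot)\|^2_{L^{12/7}(J'^*)}\le C\ell^3\inf_{J'}\Psi .$$
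For $s>0$, we apply (\ref{CARL}) to the maximal dyadic cubes $J''\subset J$ with $\inf_{J''}\Psi>s$. This yields
$$\sum_{J'\subset J}c_{J'}\inf_{J'}\Psi\le C\int_0^\infty|\{\Psi>s\}|\,ds=C\int\Psi\,dx\le C\int_{J^*}g(t,x)^2dx,$$
because $\mathcal M$ is bounded on $L^{7/6}$. Integration over $t\in I^*$ ends the proof.
\end{proof}

\begin{proposition}[\bf Summability along the scales]\label{SUM}
Define $E$ and $\widetilde E$ with $g$ in place of $|\vec\nabla\otimes\vec u|$. With the convention $0/0=0$, we have for $\nu$-almost every $z$
$$\sum_{j\ge0}\Big(\frac{2^{-j}}{h(2^{-j})}\Big)^{1/2}\frac{\widetilde E(z,2^{-j})}{E(z,4\cdot2^{-j})^{1/2}}<+\infty .$$
\end{proposition}

\begin{proof}
Let $m_R>0$. Summing over the children $R'$ of $R$, the Cauchy--Schwarz inequality and the concavity of the square root give
$$\sum_{R'}\sqrt{\nu(R')m_{R'}}\le\sqrt{\nu(R)(m_R-\beta_R)}\le\sqrt{\nu(R)m_R}-\frac{\beta_R}2\sqrt{\frac{\nu(R)}{m_R}} .$$
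These inequalities telescope along the generations. Hence
$$\sum_R\beta_R\sqrt{\frac{\nu(R)}{m_R}}\le2\sum_{\ell_R=1}\sqrt{\nu(R)m_R}<+\infty .$$
Let $z\in R$ and $\ell=\ell_R$. By (\ref{INCL}) and Lemma \ref{PACK}, we have $m_R\le C\ell E(z,4\ell)$ and $\beta_R\ge(\nu(R)/h(\ell))^{1/2}\,\ell\,\widetilde E(z,\ell)$. Therefore
$$\beta_R\sqrt{\frac{\nu(R)}{m_R}}\ge c\int_R\Big(\frac{\ell}{h(\ell)}\Big)^{1/2}\frac{\widetilde E(z,\ell)}{E(z,4\ell)^{1/2}}\,d\nu(z).$$
Summing over $R$, we see that the series of the statement is $\nu$-integrable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{EXACT} A)]
Suppose that $\Ph(\Sigma^*(\vec u))>0$. By Proposition \ref{COST} A), some compact set $K\subset\Sigma^*(\vec u)$ has positive measure. Let $\nu$ be a Frostman measure on $K$. Let $g=|\vec\nabla\otimes\vec u|$ on a compact neighborhood of $K$ in $\Omega$, and $g=0$ elsewhere. Proposition \ref{SUM} provides $z\in K$ such that, for $k_0$ large,
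$$\sum_{k\ge k_0}\omega_ka_k<+\infty,\quad\text{where}\quad\omega_k=\Big(\frac{\theta^k/4}{h(\theta^k/4)}\Big)^{1/2},\quad a_k=\frac{\widetilde E(z,\theta^k/4)}{E(z,\theta^k)^{1/2}} .$$
The sequence $(\omega_k)$ is non-increasing, and (\ref{TEST}) says that $\sum\omega_k=+\infty$. By Proposition \ref{COST} B), the partial sums of $a_k-\frac1{4C_0}$ are at least $-C_z$. Abel summation then gives
$$\sum_{k=k_0}^{n-1}\omega_ka_k\ge\frac1{4C_0}\sum_{k=k_0}^{n-1}\omega_k-C_z\,\omega_{k_0}\longrightarrow+\infty,$$
which is a contradiction.
\end{proof}

\section{Singular solutions of the inequality.}

We turn to Theorem \ref{EXACT} B). Scheffer \cite{SCH1,SCH2} built solutions of the inequality whose singular set has dimension at least $\xi$, for any given $\xi<1$; see O\.za\'nski \cite{OZA} for a modern account. We take from Scheffer the axisymmetric fields with prescribed modulus, the action of the pressure at a distance, the fast oscillations in time and the Cantor set on the axis. His solutions lose a fixed fraction of their energy at each generation. To reach the threshold (\ref{TEST}), the fractions lost must be summable, and this is what Lemma \ref{TRANS} makes possible.

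Let $(\varrho,\vartheta,x_3)$ be cylindrical coordinates. A function is \emph{axisymmetric} if it does not depend on $\vartheta$. A field is \emph{meridian} if it is a combination of $\vec e_\varrho$ and $\vec e_3$ with axisymmetric coefficients. Let $\mathcal V$ be the space of smooth divergence-free meridian fields with compact support away from the axis. It contains $\vec\nabla\psi\wedge\vec\nabla\vartheta$ for every axisymmetric test function $\psi$ supported away from the axis.

For a tensor $\mathbb T$, let $\Pi(\mathbb T)=(-\Delta)^{-1}\sum\partial_i\partial_j\mathbb T_{ij}$. For $\vec v,\vec w\in\mathcal V$, let
$$\pi(\vec v,\vec w)=\Pi\big(\vec v\otimes\vec w-(\vec v\cdot\vec w)\,\et\otimes\et\big).$$
This function is smooth and axisymmetric. It vanishes if $\vec v$ and $\vec w$ have disjoint supports. The map $\pi$ commutes with dilations and with translations along the axis.

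We look for a smooth field
\begin{equation}\label{ANS}
\vec u=\vec v+\sqrt{W-|\vec v|^2}\;\et,\qquad\vec v\in\mathcal V,\quad W\text{ axisymmetric},
\end{equation}
and take $p=\Pi(\vec u\otimes\vec u)$, so that (\ref{POIS}) holds. Then $\Div\vec u=0$ and $|\vec u|^2=W$. The divergence of the cross terms of $\vec u\otimes\vec u$ is an axisymmetric multiple of $\et$, hence is itself divergence-free. Thus $p=\Pi(W\et\otimes\et)+\pi(\vec v,\vec v)$, and (\ref{LEI}) with $\vec f=0$ becomes
\begin{equation}\label{GOAL}
\partial_tW+\mathcal F(W,\vec v)\le2\vec u\cdot\Delta\vec u,
\end{equation}
where
$$\mathcal F(W,\vec v)=\vec v\cdot\vec\nabla\big(W+2\Pi(W\et\otimes\et)+2\pi(\vec v,\vec v)\big).$$

Let $d=1-(\varrho-2)^2-x_3^2$ and let $\mathcal T$ be the solid torus $\{d>0\}$. Put $G=e^{-1/d}$ on $\mathcal T$ and $G=0$ elsewhere. Then
\begin{equation}\label{PROF}
|\vec\nabla G|\le CG^{1/2},\qquad\Delta G\ge-CG .
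\end{equation}
Indeed, $\Delta G/G=4(1-d)(d^{-4}-2d^{-3})+d^{-2}\Delta d$ tends to $+\infty$ as $d\to0$.

\begin{lemma}[\bf Transport by the pressure]\label{TRANS}
Let $\vec V$ be a smooth meridian field. There are finitely many pairs $\vec w_l,\vec a_l\in\mathcal V$ such that
\begin{itemize}
\item for each $l$, the supports of $\vec w_l$ and $\vec a_l$ are disjoint,
\item $|\vec w_l|+|\vec a_l|\le CG^{3/2}$ and $|\vec\nabla\otimes\vec w_l|+|\vec\nabla\otimes\vec a_l|\le CG$,
\item $\sum_l\vec w_l\cdot\vec\nabla\pi(\vec a_l,\vec a_l)=\Div(G^2\vec V)$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $y\in\overline{\mathcal T}$, and let $\mathcal C$ be its orbit under rotations about the axis. We claim that the vectors $\vec\nabla\pi(\vec a,\vec a)(y)$, for $\vec a\in\mathcal V$ supported in $\mathcal T\setminus\mathcal C$, span the meridian plane at $y$.

Let $\vec\eta$ be a vector of this plane which is orthogonal to all of them. Let $\Theta$ be the average over rotations of $x\mapsto\vec\eta\cdot\vec\nabla_y(4\pi|y-x|)^{-1}$. It is axisymmetric and harmonic outside $\mathcal C$, and it tends to $0$ at infinity. For $\vec a$ as above, rotation invariance gives
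$$0=\vec\eta\cdot\vec\nabla\pi(\vec a,\vec a)(y)=\int\Big(\nabla^2\Theta(\vec a,\vec a)-|\vec a|^2\varrho^{-1}\partial_\varrho\Theta\Big)\,dx .$$
Take $\vec a=n^{-1}\vec\nabla(\chi\sin(n\varrho))\wedge\vec\nabla\vartheta$, with $\chi\in\mathcal D(\mathcal T\setminus\mathcal C)$ axisymmetric, and let $n\to\infty$. We get
$$\int\chi^2\varrho^{-2}\big(\partial_3^2\Theta-\varrho^{-1}\partial_\varrho\Theta\big)\,dx=0.$$
The phase $nx_3$ gives the same identity with $\partial_\varrho^2\Theta$ in place of $\partial_3^2\Theta$. As $\chi$ is arbitrary, $\partial_3^2\Theta=\partial_\varrho^2\Theta=\varrho^{-1}\partial_\varrho\Theta$ on $\mathcal T\setminus\mathcal C$. The sum of these three terms is $\Delta\Theta=0$, so $\partial_3^2\Theta=0$ there. By analyticity, $\partial_3^2\Theta=0$ on the connected set $\R^3\setminus\mathcal C$. Thus $\Theta$ is affine on the axis, and so it vanishes there. But
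$$\Theta(s\vec e_3)=-\frac{\vec\eta\cdot(y-s\vec e_3)}{4\pi|y-s\vec e_3|^3}.$$
Hence $\vec\eta\cdot y=\vec\eta\cdot\vec e_3=0$, which forces $\vec\eta=0$. This proves the claim.

Consequently there are two fields $\vec a$, supported in $\mathcal T\setminus\mathcal C$, for which the vectors $\vec\nabla\vartheta\wedge\vec\nabla\pi(\vec a,\vec a)$ form a basis of the meridian plane at every point near $\mathcal C$. By compactness and an axisymmetric partition of unity, we may write
$$\vec V=\sum_l\alpha_l\,\vec\nabla\vartheta\wedge\vec\nabla\pi(\vec a_l,\vec a_l)\qquad\text{on }\overline{\mathcal T},$$
where $\alpha_l$ is smooth and axisymmetric, with support disjoint from that of $\vec a_l$. Put $\vec w_l=\vec\nabla(G^2\alpha_l)\wedge\vec\nabla\vartheta$. The last property follows from the identity
$$(\vec\nabla\psi\wedge\vec\nabla\vartheta)\cdot\vec\nabla P=\Div(\psi\,\vec\nabla\vartheta\wedge\vec\nabla P).$$
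The bounds follow from (\ref{PROF}) and from the fact that $\vec a_l$ has compact support in $\mathcal T$.
\end{proof}

For $i\in\{0,1\}$, we apply the lemma to $\vec V^i(x)=x-i\vec e_3$ and call the resulting fields $\vec w^i_l,\vec a^i_l$. Below, $C$ and $c$ depend only on these fields. We now assume that (\ref{TEST}) fails and normalize $h(1)=1$.

\step{Step 1 : The Cantor set.}

Let $\phi_n=(2^nh(2^{-n}))^{1/2}$ and $r_n=2^{-n}\phi_n^{-2}$. We have $1\le\phi_n\le\phi_{n+1}\le\sqrt2\,\phi_n$, and
$$\sum_n\frac1{\phi_n}<+\infty,\qquad\frac{r_n}4\le r_{n+1}\le\frac{r_n}2,\qquad h(r_n)\ge r_n\phi_n^2=2^{-n}.$$
For $\sigma=(\sigma_0,\dots,\sigma_{n-1})\in\{0,1\}^n$, let $\xi_\sigma=\sum_{j<n}\sigma_j(r_j-r_{j+1})$. The $2^n$ intervals $[\xi_\sigma,\xi_\sigma+r_n]$ have disjoint interiors, and their unions decrease to a compact set $\mathcal K\subset[0,1]$.

Let us put on $\mathcal K$ the image of the uniform measure on $\{0,1\}^{\mathbb N}$. If $r_{n+1}<r\le r_n$, an interval of length $2r$ has mass at most $4\cdot2^{-n}\le8h(r)$. Therefore, for any $T$,
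\begin{equation}\label{POS}
\Ph\big(\{(T,\xi\vec e_3):\ \xi\in\mathcal K\}\big)>0 .
\end{equation}

\step{Step 2 : Moving the energy.}

Two constants $\delta\in(0,1)$ and $C_*>1$, depending only on the fields $\vec w^i_l,\vec a^i_l$, will be fixed in Step 3. Let $\Lambda=12\delta^{-3}$, and choose $n_0$ such that $16C_*\Lambda\sum_{n\ge n_0}\phi_n^{-1}\le\log2$. Put
$$t_{n_0}=0,\qquad t_{n+1}=t_n+\Lambda r_n^2/\phi_n,\qquad T=\lim t_n.$$
Let $\lambda$ be smooth and non-increasing on $[0,T)$, equal to $r_n$ near $t_n$, and such that $|\lambda'|\le2\phi_n/(\Lambda r_n)$ on $[t_n,t_{n+1}]$. Let $\chi:[0,T)\to[0,1]$ be smooth, equal to $0$ near each $t_n$ and to $1$ on the support of $\lambda'$. By the choice of $n_0$,
$$\kappa(t)=\exp\Big(-C_*\int_0^t\lambda^{-2}\Big)\in[\tfrac12,1].$$

Let $t\in[t_n,t_{n+1}]$. For $\sigma=(\sigma',\sigma_n)\in\{0,1\}^{n+1}$, define
$$y_\sigma=\frac{x-\big(\xi_{\sigma'}+\sigma_n(r_n-\lambda)\big)\vec e_3}{\lambda},\qquad b=2^{-\frac{n+1}2}\lambda^{-\frac32},\qquad g_\sigma=b\,G(y_\sigma).$$
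Note that $b\ge\phi_n/(\sqrt2\,r_n)$. The support of $g_\sigma$ lies in
\begin{equation}\label{SUPP}
\{r_n/4\le\varrho\le3r_n,\ |x_3-\xi_{\sigma'}|\le r_n\}.
\end{equation}
So a point belongs to at most six of these supports, and all of them lie in the compact set $\mathcal A_n=\{r_n/4\le\varrho\le3r_n,\ |x_3|\le2\}$.

We add a background: $\zeta=(1+|x|^2)^{-2}$ and $g_*=\varrho\zeta$. Set
$$S=g_*^2+\sum_\sigma g_\sigma^2,\qquad W_0=\kappa^2S .$$
At time $t_{n+1}$, each term $g_\sigma^2$ is merely split into two equal halves. Hence $S$ is smooth on $[0,T)\times\R^3$. Since $\partial_ty_\sigma=-(\lambda'/\lambda)\vec V^{\sigma_n}(y_\sigma)$ and $\Div\vec V^i=3$,
\begin{equation}\label{DTS}
\partial_tS=-\frac{b^2\lambda'}{\lambda}\sum_\sigma\big[\Div(G^2\vec V^{\sigma_n})\big](y_\sigma).
\end{equation}

Assign distinct powers $k_{\sigma,l}$ of $5$ to the pairs $(\sigma,l)$. With a fast variable $\tau$, define
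$$\vec v(t,\tau,x)=\sum_{\sigma,l}\Big(\frac{2\lambda'}{\delta^2}\cos(2k_{\sigma,l}\tau)\,\vec w_l^{\sigma_n}(y_\sigma)+\delta\kappa b\chi\cos(k_{\sigma,l}\tau)\,\vec a_l^{\sigma_n}(y_\sigma)\Big).$$
Then $\mathcal F(W_0,\vec v)$ is a trigonometric polynomial in $\tau$, and we compute its mean. The terms which are linear in $\vec v$ have mean zero. A product of three cosines has mean zero unless one frequency is the sum of the other two. Among the numbers $5^j$ and $2\cdot5^j$, the only such relations are $5^j+5^j=2\cdot5^j$, and the mean is then $1/4$. Moreover, $\pi(\vec w^i_l,\vec a^i_l)=0$. Since $\chi^2\lambda'=\lambda'$, Lemma \ref{TRANS} and (\ref{DTS}) give
\begin{equation}\label{MEAN}
\frac1{2\pi}\int_0^{2\pi}\mathcal F(W_0,\vec v)\,d\tau=\frac{\kappa^2b^2\lambda'}{\lambda}\sum_{\sigma,l}\big[\vec w_l^{\sigma_n}\cdot\vec\nabla\pi(\vec a_l^{\sigma_n},\vec a_l^{\sigma_n})\big](y_\sigma)=-\kappa^2\partial_tS .
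\end{equation}

\step{Step 3 : The viscous term.}

Let $g=\sqrt S$ and $\Gamma=\max_\sigma G(y_\sigma)\le1$, so that $b\Gamma\le g$. The choice of $\Lambda$ ensures that $2\delta^{-2}|\lambda'|\le\delta b/2\le\delta\kappa b$. By the bounded overlap, Lemma \ref{TRANS} and (\ref{PROF}), we have on $\mathcal A_n$
$$|\vec v|\le C\delta\kappa b\,\Gamma^{3/2},\qquad|\vec\nabla\otimes\vec v|\le C\kappa b\,\Gamma/\lambda,\qquad|\vec\nabla g|\le C(g_*+b\,\Gamma^{1/2})/\lambda .$$
We fix $\delta$ so small that $\vec m=\vec v/(\kappa g)$ satisfies $|\vec m|\le1/2$. These bounds also give $|\vec\nabla\otimes\vec m|\le C/\lambda$.

Let $\vec u_0$ be the field (\ref{ANS}) built from $W_0$ and $\vec v$. On $\mathcal A_n$ we have $\vec u_0=\kappa g\,\vec n$, where $\vec n=\vec m+\sqrt{1-|\vec m|^2}\,\et$ is a unit vector. As $\varrho\ge\lambda/4$ there, $|\vec\nabla\otimes\vec n|\le C/\lambda$. Next, differentiating $g^2=g_*^2+\sum g_\sigma^2$ twice and using the Cauchy--Schwarz inequality, we find
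$$g\Delta g\ge g_*\Delta g_*+\sum_\sigma g_\sigma\Delta g_\sigma\ge-C\lambda^{-2}g^2.$$
Here we used (\ref{PROF}) and $\Delta g_*=\zeta/\varrho+2\partial_\varrho\zeta+\varrho\Delta\zeta\ge-Cg_*$. Thus, on $\mathcal A_n$,
$$\vec u_0\cdot\Delta\vec u_0=\kappa^2\big(g\Delta g-g^2|\vec\nabla\otimes\vec n|^2\big)\ge-C\lambda^{-2}W_0 .$$
Outside $\mathcal A_n$, $\vec u_0=\kappa\zeta\,\vec e_3\wedge x$ is smooth and satisfies $|\Delta\vec u_0|\le C|\vec u_0|$. Since $\lambda\le1$, we may fix $C_*$ so that, everywhere,
\begin{equation}\label{VISC}
\vec u_0\cdot\Delta\vec u_0\ge-(C_*-1)\lambda^{-2}W_0 .
\end{equation}

\step{Step 4 : Fast oscillations.}

By (\ref{MEAN}), $\mathcal F(W_0,\vec v)+\kappa^2\partial_tS$ has a periodic primitive $Z(t,\tau,x)$ in $\tau$ with mean zero. The function $Z$ is smooth and axisymmetric, it is supported in $\mathcal A_n$, and it vanishes for $t$ near $t_n$ and $t_{n+1}$. For a large $N$, we set $\tau=Nt$ and
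$$W=W_0-N^{-1}Z(t,Nt,x).$$
On $[t_n,t_{n+1}]$, let $\vec u$ be given by (\ref{ANS}) with this $W$ and with $\vec v(t,Nt,x)$.

Let $n$ be fixed. On $\mathcal A_n$, we have $W_0-|\vec v|^2\ge\frac34W_0$, and $W_0\ge g_*^2/4$ has a positive lower bound. So for large $N$ the field $\vec u$ is well defined and smooth, $W\ge W_0/2$, and $\vec u-\vec u_0=O(1/N)$ together with its space derivatives. Moreover, $\partial_tW_0=-2C_*\lambda^{-2}W_0+\kappa^2\partial_tS$, and the definition of $Z$ gives
$$\partial_tW+\mathcal F(W,\vec v)=-2C_*\lambda^{-2}W_0+O(1/N).$$
All these errors are uniform on $[t_n,t_{n+1}]\times\mathcal A_n$, and they vanish outside $\mathcal A_n$. By (\ref{VISC}),
$$\partial_tW+\mathcal F(W,\vec v)-2\vec u\cdot\Delta\vec u\le-2\lambda^{-2}W_0+O(1/N)\,1_{\mathcal A_n}.$$
Hence (\ref{GOAL}) holds for $N=N_n$ large enough. Near each $t_n$ we have $\vec u=\kappa\sqrt S\,\et$, so the pieces form a smooth field on $[0,T)\times\R^3$.

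For $t<T$, $\vec u$ and $p$ belong to every space $H^k(\R^3)$. Integrating (\ref{GOAL}) shows that $\vec u\in L^\infty_tL^2_x\cap L^2_t\dot H^1_x$ on $(0,T)$. In particular, $\vec u\in L^{10/3}$ and $p\in L^{5/3}$. We extend both by $0$ for $t\ge T$. To check (\ref{LEI}), we multiply (\ref{GOAL}) by a test function $\varphi\ge0$ and integrate over $t<s<T$. We then drop the non-negative term $\int|\vec u(s)|^2\varphi(s)\,dx$ and let $s\to T$.

\step{Step 5 : The singular points.}

Let $\xi\in\mathcal K$ and $z=(T,\xi\vec e_3)$. Take $n$ large, so that $T-t_n\le2\Lambda r_n^2/\phi_n<r_n^2$. Let $t\in[t_n,t_{n+1}]$. By (\ref{SUPP}), the ball $B=B(\xi\vec e_3,4r_n)$ contains the support of some $g_\sigma$. Since $|\vec u|^2\ge g_\sigma^2/8$, we have $|\vec u|\ge c\phi_n/r_n$ on a subset of $B$ of measure at least $cr_n^3$. Thus $z\in\Sigma(\vec u)$.

On the other hand, $|\vec u|\le1$ where $\varrho<r_n/4$. Poincar\'e's inequality then gives $\int_B|\vec\nabla\otimes\vec u|^2dx\ge c\phi_n^2/r_n$. Integrating over $[t_n,t_{n+1}]$, we obtain $E(z,4r_n)\ge c\phi_n$, so $z\in\Sigma^*(\vec u)$. With (\ref{POS}), this proves Theorem \ref{EXACT} B). \qed

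\medskip
For $h(r)=r\log^3(1/r)$, the set $\Sigma(\vec u)\cap\Sigma^*(\vec u)$ obtained in this way has dimension exactly one. Note also that $\vec u$ is the limit, in $L^2_tH^1_x$, of the bounded solutions $1_{t<t_n}\vec u$ of the inequality.

\section{Weak limits of dissipative solutions.}

To prove Theorem \ref{MAIN}, we need two more known results. The first is \cite[Theorem 5.4]{CLM2}. The second is due to Wolf \cite{WOL} and, in this form, to Chamorro, Lemari\'e-Rieusset and Mayoufi \cite{CLM1}; see \cite[Theorem 4.8]{CLM2}.

\begin{theorem}[\bf Stability of dissipativity]\label{STAB}
Under the hypotheses of Theorem \ref{MAIN}, $\vec u$ is a dissipative local weak solution with force $\vec f$.
\end{theorem}

\begin{theorem}[\bf Regularity criterion]\label{CRIT}
If $\vec u$ is a dissipative solution whose force is locally in $L^2_tH^1_x$, then $\Sigma(\vec u)=\Sigma^*(\vec u)$.
\end{theorem}

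\begin{proof}[Proof of Theorem \ref{MAIN}]
By these two theorems, $\vec u$ is dissipative and $\Sigma(\vec u)=\Sigma^*(\vec u)$. Cover $\Omega$ by countably many cylinders $Q$ as in Theorem \ref{HARM}. On each of them, $\vec U=\vec u+\vec H$ solves the Navier--Stokes inequality with a force $\vec F\in L^2(Q)\subset L^{5/3}(Q)$. Since
$$\frac1r\iint_{Q_r(z)}|\vec\nabla\otimes\vec H|^2=O(r^4),$$
we have $\Sigma^*(\vec u)\cap Q=\Sigma^*(\vec U)$. By Theorem \ref{EXACT} A), this set has zero measure $\Ph$.
\end{proof}

The test also applies to suitable solutions with a divergence-free force in $L^q_{\rm loc}$, $q>5/2$, which is the setting of \cite{LR}. Such solutions solve the inequality, and they satisfy $\Sigma(\vec u)\subset\Sigma^*(\vec u)$ by the criterion of Caffarelli, Kohn and Nirenberg \cite{CKN,LS}.

\end{document}
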